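\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\KH}{KH}
\DeclareMathOperator{\KC}{KC}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\GW}{GW}

\title[Cancellation over finite fields]{Cancellation of projective modules over finite fields\\ and the boundary at infinity}
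\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=\Spec(A)$ be a smooth affine variety of dimension $d\ge4$ over a finite field in which $(d-1)!$ is invertible, and let $P$ be a projective $A$-module of rank $d-1$. We show that: (1) the isomorphism classes of modules stably isomorphic to $P$ form a finite abelian group, which is an explicit quotient of $\CH^d(X,1)/(d-1)!$; (2) if $X$ has a normal crossing compactification with boundary complex $\Gamma$, then this group is a quotient of $H_2(\Gamma,\Z)/(d-1)!$; and (3) the resulting bound is attained, with any divisor of $(d-1)!$ as its value. As an application, cancellation holds in rank $d-1$ on the complement of a smooth ample divisor.
\end{abstract}

\maketitle

\section{Introduction}

This article studies the cancellation problem over finite fields in the first rank not covered by the classical theorems. Except in Section \ref{sec:ex}, $k$ is a finite field of characteristic $p$, and $X=\Spec(A)$ is a connected smooth affine $k$-scheme of dimension $d$ satisfying
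\begin{equation}\tag{\textbf H}
d\ge 4\qquad\text{and}\qquad p\nmid (d-1)!.
\end{equation}
For a projective $A$-module $P$, let $\CC(P)$ be the set of isomorphism classes of modules stably isomorphic to $P$. The module $P$ is \emph{cancellative} if $\CC(P)$ has one element.

\subsection{Cancellation in rank $d-1$}
Over a finitely generated ring of dimension $d\ge2$, projective modules of rank at least $d$ are cancellative. This is due to L.~N.~Vaserstein \cite{SV} for free modules, and to N.~Mohan Kumar, M.~P.~Murthy and A.~Roy \cite{MMR} in general.

Over an algebraically closed field, cancellation in rank $d-1$ is the subject of A.~A.~Suslin's cancellation conjecture. For smooth varieties, J.~Fasel, R.~A.~Rao and R.~G.~Swan \cite{FRS} proved it for free modules when $(d-1)!$ is invertible. J.~Fasel \cite{Fas} proved it for all modules when $d!$ is invertible, following work of A.~Asok and J.~Fasel \cite{AF} and of P.~Du \cite{Du}. The field $\overline{\mathbb F}_p$ had been treated under (\textbf H) by A.~M.~Dhorajia and M.~K.~Keshari \cite{DK}. Real varieties with few real points are treated by S.~Banerjee, J.~Fasel and S.~Lerbet \cite{BFL}.

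In the other direction, N.~Mohan Kumar \cite{MK} constructed non-free stably free modules of prime rank $\ell$ in dimension $\ell+1$, over fields carrying a suitable irreducible polynomial. So one cannot expect unconditional cancellation over a field that is not algebraically closed, and over a finite field the problem takes the following form.

\begin{question}\label{Q}
Let $P$ be a projective $A$-module of rank $d-1$. What is the set $\CC(P)$? Is it finite, and which geometric conditions on $X$ force $P$ to be cancellative?
\end{question}

To our knowledge even the finiteness was not known, including for free $P$. We answer Question \ref{Q} under (\textbf H).

A \emph{good compactification} of $X$ is a smooth projective $k$-scheme $\overline X$ containing $X$ as a dense open subset, such that $D=\overline X\setminus X$ is a strict normal crossing divisor. Its \emph{boundary complex} $\Gamma$ has one $(r-1)$-simplex for each connected component of an intersection of $r$ distinct irreducible components of $D$. All components are taken over $k$, not over $\overline k$. The following is proved in Theorem \ref{main}.

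\begin{theorem}\label{A}
Assume \textup{(\textbf H)}, and let $P$ be a projective $A$-module of rank $d-1$.
\begin{enumerate}
\item The group $\CH^d(X,1)/(d-1)!$ is finite, and $\CC(P)$ is in canonical bijection with the cokernel of a homomorphism
\[
\Aut(A\oplus P)\longrightarrow \CH^d(X,1)/(d-1)!.
\]
\item If $X$ has a good compactification, then $\CH^d(X,1)/(d-1)!\cong H_2(\Gamma,\Z)/(d-1)!$. In particular, $P$ is cancellative whenever the latter group vanishes.
\end{enumerate}
\end{theorem}

For instance, the conclusion of Suslin's conjecture holds over $k$ itself when $D$ is a smooth ample divisor, or a transversal union of such divisors [Corollary \ref{ample}].

The proof has three steps. First, the theorem of M.~Kerz and S.~Saito on Kato's conjecture computes $\CH^d(X,1)$ modulo $(d-1)!$ [Proposition \ref{chow}]. Second, we attach to two unimodular elements of $A\oplus P$ a difference class in $\CH^d(X,1)$, and show that it classifies them up to homotopy, apart from $p$-primary torsion [Proposition \ref{group}]. As in \cite{AF,Du,Fas}, the difficulty is a secondary obstruction supported at closed points. Over a finite field $\CH_0(X)$ need not be divisible, so we remove this obstruction differently, by combining the suspension theorem of A.~Asok, T.~Bachmann and M.~J.~Hopkins with the slice filtration. Third, we follow Suslin's method \cite{Sus} of turning divisibility into cancellation by means of factorial rows [Proposition \ref{divisible}].

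\subsection{Counting stably free modules}
The bound in Theorem \ref{A} cannot be improved. In Theorem \ref{example} we prove the following.

\begin{theorem}\label{B}
Let $k$ be any finite field, let $d\ge3$, and let $C$ be the complement in $\PP^1_k$ of a closed point of degree $m\ge 2$. Then $C^{d-1}\times\Gm$ carries at least $\gcd(m,(d-1)!)$ pairwise non-isomorphic stably free modules of rank $d-1$. Under \textup{(\textbf H)} it carries exactly this many.
\end{theorem}

We do not prove Theorem \ref{A} for $d=3$, for $p<d$, or for singular algebras.

\subsection{Notations}
Rings are commutative, modules are finitely generated, and projective modules have constant rank. Motivic cohomology is written $H^{a,b}$. For an abelian group $M$, we write $M/m$ and $M[m]$ for the cokernel and kernel of multiplication by $m$. Throughout,
\[
n=d-1,\qquad N=n!,\qquad G=\CH^d(X,1)=H^{2d-1,d}(X,\Z).
\]
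Under (\textbf H), $p$ is odd, $N$ is even, and $d\le 2n-2$.

\section{Preliminaries}
We collect here the results quoted from the literature, together with two lemmas that adapt them to our setting.

\subsection{Unimodular elements}
Let $E$ be a projective $A$-module of rank $d$, and let $\Um(E)$ be its set of unimodular elements. We have $E/Av\cong E/Aw$ if and only if $v$ and $w$ lie in the same $\Aut(E)$-orbit.

\emph{Homotopy} is the equivalence relation on $\Um(E)$ generated by $v(0)\sim v(1)$ for $v(T)\in\Um(E[T])$. Projective $A[T]$-modules are extended from $A$ by \cite{Lin}. Hence homotopic elements lie in the same orbit.

Given $w\in\Um(E)$, choose a splitting $E=Aw\oplus Q$ and write elements of $E$ as pairs $(a,q)$. The \emph{elementary automorphisms} are the composites of the maps
\[
(a,q)\mapsto(a+\varphi(q),q),\qquad (a,q)\mapsto(a,q+aq_0)\qquad(\varphi\in Q^*,\ q_0\in Q).
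\]
They preserve homotopy classes, and they lift along surjections of rings.

\begin{theorem}[\cite{SV,MMR}; see also {\cite[Theorem 1.1]{DK}}]\label{MMR}
Let $B$ be a finitely generated $\Z$-algebra, and let $Q$ be a projective $B$-module of rank at least $\max(2,\dim B)$. Then the elementary automorphisms act transitively on $\Um(B\oplus Q)$, and $Q$ is cancellative.
\end{theorem}

Thus, if $P$ has rank $n$ and $E=A\oplus P$, the rule $v\mapsto E/Av$ gives a bijection
\begin{equation}\label{orbits}
\Aut(E)\backslash\Um(E)\ \cong\ \CC(P).
\end{equation}

\begin{theorem}[\cite{Sus}]\label{factorial}
If $(x_0,\dots,x_n)$ is a unimodular vector over any ring, then $(x_0^{n!},x_1,\dots,x_n)$ is the first column of an invertible matrix.
\end{theorem}

The next lemma carries this over to projective modules. The use of the double ring in its proof is a known device; compare \cite[Proposition 3.3]{RV}, \cite{DK} and \cite[\S2]{Ban}.

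\begin{lemma}\label{power}
Let $E=Aw\oplus Q$ and $(a,q)\in\Um(E)$. Then $(a^N,q)$ lies in the $\Aut(E)$-orbit of $w$.
\end{lemma}

\begin{proof}
Choose a free submodule $F\subset Q$ of rank $n$ and a non-zero $s\in A$ with $sQ\subset F$. We have $\dim A/s^2A\le n$. By Theorem \ref{MMR}, $(a,q)$ is homotopic to an element congruent to $w$ modulo $s^2E$. A homotopy of $(a,q)$ induces one of $(a^N,q)$. So we may assume that $a\equiv1 \bmod s$ and $q\in sF$.

Write $q=(q_1,\dots,q_n)$ in a basis of $F$. The vector $(a,q_1,\dots,q_n)$ is unimodular over $A$, because $a$ is a unit modulo $s$ and $F_s=Q_s$. Put
\[
A'=\{(x,y)\in A\times A: x\equiv y \bmod s\}.
\]
Every maximal ideal of $A'$ contains the kernel of one of the two projections onto $A$. Hence $((a,1),(q_1,0),\dots,(q_n,0))$ is unimodular over $A'$. Theorem \ref{factorial} gives $\sigma_1,\sigma_2\in\Aut(Aw\oplus F)$, congruent modulo $s$, with $\sigma_1w=(a^N,q)$ and $\sigma_2w=w$.

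Let $\sigma=\sigma_1\sigma_2^{-1}$. Both $\sigma$ and $\sigma^{-1}$ have the form $1+s\tau$, with $\tau$ an endomorphism of $Aw\oplus F$. Since $sE\subset Aw\oplus F\subset E$, their extensions to $E_s$ preserve $E$. Thus $\sigma\in\Aut(E)$ and $\sigma w=(a^N,q)$.
\end{proof}

\subsection{Motivic homotopy theory}
We use the following facts from \cite{Mor}. The space $\A^d\setminus0\simeq S^{2d-1,d}$ is $\A^1$-$(n-1)$-connected, and its homotopy sheaves are $S^1$-stable in degrees at most $2n-2$. Its pointed self-maps are classified by $\GW(k)$. The map $(x_0,\dots,x_n)\mapsto(x_0^N,x_1,\dots,x_n)$ has class $N_\epsilon=\frac N2(1+\langle-1\rangle)$. Finally, the homotopy sheaves of a motivic spectrum over $k$ are unramified, so their sections inject into the stalks at generic points.

\begin{theorem}[{\cite[Theorem 6.3.1]{ABH}}]\label{ABH}
For $i\le 2d-4$, the $\PP^1$-stabilization map
\[
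\pi_i^{\A^1}(\A^d\setminus0)\longrightarrow\pi_i^{\A^1}\big(\Omega^\infty_{\PP^1}\Sigma^\infty_{\PP^1}(\A^d\setminus0)\big)
\]
becomes an isomorphism after inverting $p$.
\end{theorem}

Indeed, the cited theorem says that, after inverting $p$, the fibre of $S^{2r-1,r}\to\Omega^{2,1}S^{2r+1,r+1}$ is weakly $S^{4r-3,2r}$-cellular for $r\ge 3$. It is therefore $(2r-4)$-connected. One applies this for every $r\ge d$.

Let $\one\in\SH(k)$ be the sphere spectrum \emph{with $p$ inverted}. Write $f_q\one$ for its effective covers and $s_q\one$ for its slices.

\begin{theorem}\label{slices}
\begin{enumerate}
\item \textup{\cite[Theorem 2.12]{RSO}} The unit map identifies $s_0\one$ with $H\Z[1/p]$. For $q\ge1$, the slice $s_q\one$ is a finite sum of spectra $\Sigma^{q+i,q}H\Z/m$ with $i\ge0$, $m\ge1$ and $p\nmid m$.
\item \textup{\cite[Theorem 7.3]{Lev}} Given $a,b,q$, there is $q'\ge q$ such that the map
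\[
\pi_{a,b}(f_{q'}\one)(K)\to\pi_{a,b}(f_q\one)(K)
\]
is zero for every finitely generated field $K/k$ of transcendence degree $d$.
\end{enumerate}
\end{theorem}

Let $V(E)\to X$ be the vector bundle whose module of sections is $E$, and let $E^\circ$ be the complement of its zero section. The sections of $E^\circ\to X$ are the unimodular elements of $E$.

\begin{lemma}\label{naive}
Let $E=Aw\oplus Q$, and let $\mathscr S$ be the motivic localization of $E^\circ$ over $X$. Then $\pi_0\mathscr S(X)$ is the set of homotopy classes in $\Um(E)$.
\end{lemma}

\begin{proof}
On smooth $X$-schemes, consider the map of stacks $\mathrm{Vect}_n\to\mathrm{Vect}_d$ that adds a trivial line bundle. Its homotopy fibre over $E$ is the scheme $\widetilde E$ of pairs $(v,\varphi)\in V(E)\times_X V(E^*)$ with $\varphi(v)=1$. Both stacks satisfy Nisnevich descent, and their presheaves of isomorphism classes are $\A^1$-invariant on affine schemes by \cite{Lin}. By \cite[Theorem 2.2.4]{AHW}, these properties imply that naive and motivic homotopy classes of maps from a smooth affine $X$-scheme to $\widetilde E$ agree.

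The map $\widetilde E\to E^\circ$ is a torsor under a vector bundle, hence a motivic equivalence. Such torsors are trivial over $X$ and $X\times\A^1$, so the map is also bijective on naive homotopy classes of sections.
\end{proof}

\subsection{Kato homology}
Let $m$ be prime to $p$. The \emph{Kato complex} $\KC(W)$ of a $k$-scheme $W$ of finite type has in degree $a$ the group
\[
\bigoplus_{x\in W,\ \dim\overline{\{x\}}=a}H^{a+1}(k(x),\mu_m^{\otimes a}).
\]
Its homology is written $\KH_a(W,\Z/m)$. These groups have localization sequences, proper push-forwards and finite flat pull-backs, and $f_*f^*=\deg f$ for $f$ finite flat of constant degree.

\begin{theorem}[\cite{KeS}]\label{KS}
If $W$ is connected, smooth and projective, then $\KH_a(W,\Z/m)=0$ for $a>0$, and $\KH_0(W,\Z/m)\to\KH_0(\Spec k,\Z/m)=\Z/m$ is an isomorphism.
\end{theorem}

\section{Higher Chow groups and the boundary complex}
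In this section we compute $G/N$. The passage from higher Chow groups to Kato homology, and from there to boundary complexes, is that of \cite{JS,KeS}. It is especially simple for affine schemes.

\begin{lemma}\label{etale}
Let $W$ be a smooth affine $k$-scheme of pure dimension $\delta$, and let $m$ be prime to $p$.
\begin{enumerate}
\item $H^{a,b}(W,\Z/m)=0$ if $b\ge\delta+1$ and $a\ge\delta+2$.
\item If $\delta\ge4$, then $H^{2\delta-j,\delta}(W,\Z/m)\cong\KH_{j+2}(W,\Z/m)$ for $j=0,1$, compatibly with finite \'etale pull-back.
\end{enumerate}
\end{lemma}

\begin{proof}
By Artin's vanishing theorem and $\operatorname{cd}(k)=1$, every affine open subset of $W$ has cohomological dimension at most $\delta+1$ for $m$-torsion \'etale sheaves. Let $\rho$ be the map from the \'etale site to the Zariski site. Then $R^i\rho_*\mu_m^{\otimes b}=0$ for $i>\delta+1$. By the norm residue theorem \cite{Voe},
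\[
\Z/m(b)\simeq\tau_{\le b}R\rho_*\mu_m^{\otimes b}.
\]
For $b\ge\delta+1$ the truncation has no effect, which gives (1).

For $b=\delta$, put $\mathcal H=R^{\delta+1}\rho_*\mu_m^{\otimes\delta}$. We get exact sequences
\[
H^{a-1}_{\text{\'et}}(W,\mu_m^{\otimes\delta})\to H^{a-\delta-2}_{\mathrm{Zar}}(W,\mathcal H)\to H^{a,\delta}(W,\Z/m)\to H^{a}_{\text{\'et}}(W,\mu_m^{\otimes\delta}).
\]
The outer terms vanish when $a\ge2\delta-1$ and $\delta\ge4$. The Bloch--Ogus resolution \cite{BO} identifies $H^i_{\mathrm{Zar}}(W,\mathcal H)$ with $\KH_{\delta-i}(W,\Z/m)$, which gives (2).
\end{proof}

\begin{proposition}\label{chow}
The group $G/N$ is finite. If $X$ has a good compactification with boundary complex $\Gamma$, then $G/N\cong H_2(\Gamma,\Z)/N$.
\end{proposition}

\begin{proof}
For $m$ prime to $p$, Lemma \ref{etale} gives $\CH_0(X)/m\cong\KH_2(X,\Z/m)$ and an exact sequence
\begin{equation}\label{coeff}
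0\to G/m\to\KH_3(X,\Z/m)\to\CH_0(X)[m]\to0.
\end{equation}

We first check, by induction on the dimension, that $\KH_*(W,\Z/m)$ is finite for every $W$ of finite type. We may take $m$ to be a power of a prime $\ell\neq p$. By localization we may assume that $W$ is integral, and we may shrink $W$. By Gabber's theorem \cite{IT}, after shrinking there is a finite flat map $W'\to W$ of degree prime to $\ell$, with $W'$ dense open in a smooth projective scheme. The group $\KH_*(W',\Z/m)$ is finite by Theorem \ref{KS} and induction, and $\KH_*(W,\Z/m)$ is a direct summand of it. By \eqref{coeff}, $G/N$ is finite.

Now let $\overline X$ be a good compactification. Let $D^{(r)}$ be the disjoint union of the $r$-fold intersections of components of $D$. The sequence of complexes
\[
\cdots\to\KC(D^{(2)})\to\KC(D^{(1)})\to\KC(\overline X)\to\KC(X)\to0
\]
is exact, since at each point of $D$ it is the augmented chain complex of a simplex. Theorem \ref{KS} therefore gives
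\begin{equation}\label{dual}
\KH_a(X,\Z/m)\cong\widetilde H_{a-1}(\Gamma,\Z/m).
\end{equation}

In particular $\CH_0(X)/m\cong H_1(\Gamma,\Z)/m$ for all $m$ prime to $p$. The group $\CH_0(X)$ is a quotient of $\CH_0(\overline X)$, which is finitely generated \cite{KaS}. By the structure theorem for finitely generated abelian groups, $\CH_0(X)[m]\cong H_1(\Gamma,\Z)[m]$. Comparing \eqref{coeff} with
\[
0\to H_2(\Gamma,\Z)/m\to H_2(\Gamma,\Z/m)\to H_1(\Gamma,\Z)[m]\to0,
\]
we see that $G/m$ and $H_2(\Gamma,\Z)/m$ have the same order for every $m$ dividing $N$. These orders determine a finite abelian group killed by $N$.
\end{proof}

\section{Cancellation in rank $d-1$}
Let $E$ be a projective $A$-module of rank $d$ with a unimodular element. We begin by defining the invariant that separates the orbits in \eqref{orbits}. Since $E^\circ\to X$ has a section and $H^{-1,0}(X,\Z)=0$, the Gysin sequence gives
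\[
0\to G\to H^{2d-1,d}(E^\circ,\Z)\xrightarrow{\ \partial\ }H^{2d,d}_X(V(E),\Z)=\Z\to0.
\]
Each $w\in\Um(E)$ splits this sequence.

\begin{definition}
Let $\theta_w\in H^{2d-1,d}(E^\circ,\Z)$ be the unique class with $\partial\theta_w=1$ and $w^*\theta_w=0$. The \emph{difference class} of $v,w\in\Um(E)$ is $c(v,w)=v^*\theta_w\in G$.
\end{definition}

Given a splitting $E=Aw\oplus Q$, let $\psi:E^\circ\to E^\circ$ be the $X$-morphism $(a,q)\mapsto(a^N,q)$.

\begin{lemma}\label{difference}
The class $c(v,w)$ depends on $v$ only through its homotopy class. Moreover:
\begin{enumerate}
\item $c(u,w)=c(u,v)+c(v,w)$;
\item $c(\sigma v,\sigma w)=c(v,w)$ for $\sigma\in\Aut(E)$;
\item $c(\psi v,w)=N\,c(v,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is the homotopy invariance of motivic cohomology. The class $\theta_w-\theta_v$ comes from $G$, and applying $v^*$ shows that it equals $c(v,w)$. This gives (1). By uniqueness $\sigma^*\theta_{\sigma w}=\theta_w$, which gives (2).

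The map $\psi$ fixes $w$. It extends to a finite flat endomorphism of $V(E)$, under which the zero section pulls back to $N$ times itself. Hence $\psi^*\theta_w=N\theta_w$, which gives (3).
\end{proof}

The next proposition is the main step.

\begin{proposition}\label{group}
Let $E=Aw\oplus Q$, and let $U$ be the set of homotopy classes in $\Um(E)$. Then $U$ has an abelian group structure such that:
\begin{enumerate}
\item the maps $c_w=c(-,w):U\to G$ and $\psi:U\to U$ are homomorphisms;
\item $4(\psi-N)^2=0$ on $U$;
\item the kernel and cokernel of $c_w$ are $p$-primary torsion groups.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the group structure.} Restrict the space $\mathscr S$ of Lemma \ref{naive} to the small Nisnevich site of $X$, and point it by $w$. Over an open set where $Q$ is free, it is the restriction of the motivic localization of $\A^d\setminus0$. So its stalks are $(n-1)$-connected.

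Let $\Sigma^\infty\mathscr S$ be its ordinary suspension spectrum, a sheaf of spectra on this site. By the classical Freudenthal theorem, the fibres of $\mathscr S\to\Omega^\infty\Sigma^\infty\mathscr S$ are stalkwise $(2n-2)$-connected. The site has cohomological dimension at most $d\le2n-2$. Hence
\[
U=\pi_0\mathscr S(X)=\pi_0(\Sigma^\infty\mathscr S)(X),
\]
and this is an abelian group.

The map $\psi$ is a pointed self-map of $\mathscr S$. The class $\theta_w$ is represented by a pointed map from $\mathscr S$ to the infinite loop sheaf $K(\Z(d),2d-1)$. Both extend to $\Sigma^\infty\mathscr S$, which proves (1).

\emph{Step 2: the power map.} The descent spectral sequence gives an exact sequence, compatible with $\psi$,
\[
H^d(X,\pi_d\mathscr S)\to U\to H^n(X,\pi_n\mathscr S).
\]
Locally on $X$, the map $\psi$ is the self-map of $\A^d\setminus0$ of class $N_\epsilon$. Since $k$ is finite of odd characteristic, $2\langle-1\rangle=2$ in $\GW(k)$, and so $2N_\epsilon=2N$. Self-maps act additively on homotopy sheaves in the $S^1$-stable range. Thus $2(\psi-N)$ is zero on $\pi_n\mathscr S$ and $\pi_d\mathscr S$. Its square is therefore zero on $U$, which proves (2).

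\emph{Step 3: stabilization.} Let $\mathbf E=\Sigma^\infty_{\PP^1}(E^\circ,w)\in\SH(X)$. It is Zariski locally the sphere $S^{2d-1,d}$. The class $\theta_w$ induces the Thom isomorphism
\begin{equation}\label{thom}
\mathbf E\wedge H\Z\simeq\Sigma^{2d-1,d}H\Z.
\end{equation}
Put $T_q=\mathbf E\wedge f_q\one$ for $q\ge0$, with $f_q\one$ pulled back from $k$. We regard $T_q$ as a sheaf of spectra on the Nisnevich site of $X$. Note that $T_0=\mathbf E[1/p]$.

By Theorem \ref{ABH}, the natural map $(\Sigma^\infty\mathscr S)[1/p]\to T_0$ is an isomorphism on homotopy sheaves in degrees at most $d$. Only these degrees affect $\pi_0$ of the global sections. Hence $U[1/p]\cong\pi_0T_0(X)$. By Theorem \ref{slices}(1) and \eqref{thom}, we get an exact sequence
\[
\pi_0T_1(X)\to U[1/p]\xrightarrow{\ c_w\ }G[1/p]\to\pi_{-1}T_1(X).
\]
It remains to show that $\pi_jT_1(X)=0$ for $j=0,-1$.

\emph{Step 4: the positive slices.} Let $q\ge1$ and $j\in\{0,-1\}$. By Theorem \ref{slices}(1) and \eqref{thom}, the group $\pi_j(\mathbf E\wedge s_q\one)(X)$ is a sum of groups
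\[
H^{2d-1+q+i-j,\ d+q}(X,\Z/m),\qquad i\ge0,\quad p\nmid m.
\]
The weight is at least $d+1$ and the degree is at least $2d$. So these groups vanish by Lemma \ref{etale}(1). Therefore $\pi_jT_{q+1}(X)\to\pi_jT_q(X)$ is surjective for every $q\ge1$.

On the other hand, $\pi_jT_q(X)$ has a natural finite filtration whose graded pieces are subquotients of $H^r(X,\pi_{r+j}T_q)$ for $0\le r\le d$. Sections of $\pi_{r+j}T_q$ over an \'etale $X$-scheme inject into the generic stalks. These stalks are values of a homotopy sheaf of $f_q\one$, of bidegree independent of $q$, on fields of transcendence degree $d$. By Theorem \ref{slices}(2), each of the $d+1$ towers of sheaves $(\pi_{r+j}T_q)_q$ is pro-zero. Hence the tower $(\pi_jT_q(X))_{q\ge1}$ is pro-zero. Its transition maps are surjective, so $\pi_jT_1(X)=0$. This proves (3).
\end{proof}

\begin{proposition}\label{divisible}
Let $v,w\in\Um(E)$. If $c(v,w)\in NG$, then $v$ and $w$ lie in the same $\Aut(E)$-orbit.
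\end{proposition}

\begin{proof}
Choose a splitting $E=Aw\oplus Q$, and write $c_w(v)=N\beta$. The class of $\beta$ in the cokernel of $c_w$ is killed by $N$ and by a power of $p$. So $\beta=c_w(u)$ for some $u\in U$. By Lemma \ref{difference}(3), the element $v-\psi u$ lies in $K=\ker c_w$, and $\psi(K)\subset K$.

Since $K$ is $p$-primary torsion, $2$ and $N$ act invertibly on it. Proposition \ref{group}(2) shows that $\psi-N$ is nilpotent on $K$, so $\psi$ is bijective on $K$. Thus $v\in\psi(U)$. In other words, $v$ is homotopic to $(a^N,q)$ for some $(a,q)\in\Um(E)$, and Lemma \ref{power} applies.
\end{proof}

We can now answer Question \ref{Q}.

\begin{theorem}\label{main}
Let $P$ be a projective $A$-module of rank $d-1$. Put $E=A\oplus P$ and $e=(1,0)$. Then $\gamma(\sigma)=c(\sigma e,e)$ defines a homomorphism $\gamma:\Aut(E)\to G/N$, and
\[
\CC(P)\longrightarrow\operatorname{coker}\gamma,\qquad E/Av\longmapsto c(v,e),
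\]
is a bijection. In particular, $\CC(P)$ is a finite abelian group. If $X$ has a good compactification, then $\CC(P)$ is isomorphic to a quotient of $H_2(\Gamma,\Z)/N$.
\end{theorem}

\begin{proof}
By Lemma \ref{difference}, in $G/N$ we have
\[
c(\sigma v,e)=c(\sigma v,\sigma e)+c(\sigma e,e)=c(v,e)+\gamma(\sigma).
\]
Taking $v=\tau e$ shows that $\gamma$ is a homomorphism. In view of \eqref{orbits}, the same formula shows that our map is well defined. It is surjective because the cokernel of $c_e$ is $p$-primary torsion and $p\nmid N$.

Suppose that $v$ and $w$ have the same image. Then $c(v,e)-c(\sigma w,e)\in NG$ for some $\sigma$, that is, $c(v,\sigma w)\in NG$. By Proposition \ref{divisible}, $v$ and $w$ lie in the same orbit. The last two assertions follow from Proposition \ref{chow}.
\end{proof}

\subsection{Consequences}
We record two situations in which the obstruction disappears.

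\begin{corollary}\label{ample}
Suppose that $X$ has a good compactification in which every irreducible component of $D$ is ample. Then every projective $A$-module of rank $d-1$ is cancellative. In particular, stably free $A$-modules of rank $d-1$ are free.
\end{corollary}

\begin{proof}
An ample divisor on a connected smooth projective scheme of dimension at least two is connected. Since $d\ge4$, an intersection of at most three components of $D$ is non-empty and connected, and an intersection of four is non-empty. So $\Gamma$ has the $2$-skeleton of a full simplex, and the boundary of each tetrahedron of that simplex bounds in $\Gamma$. Hence $H_2(\Gamma,\Z)=0$.
\end{proof}

The corollary covers complements of smooth hypersurfaces in $\PP^d_k$. It also covers every affine variety satisfying (\textbf H) whose projective closure is smooth and transversal to the hyperplane at infinity.

By \cite{DK}, stably isomorphic modules of rank $d-1$ become isomorphic over some finite extension of $k$. The next result specifies an extension that works for all of them.

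\begin{corollary}
Suppose that $X$ has a good compactification in which $\overline X$ and the connected components of all the $D^{(r)}$ are geometrically connected. Let $F/k$ be a finite extension of degree divisible by $(d-1)!$. Then stably isomorphic projective $A$-modules of rank $d-1$ become isomorphic over $A\otimes_kF$.
\end{corollary}

\begin{proof}
Let $f:X_F\to X$ be the projection. The two boundary complexes coincide, so $f_*$ is bijective on $\KH_3(-,\Z/N)$ by \eqref{dual}. Since $f_*f^*=[F:k]=0$ on this group, we get $f^*=0$. By \eqref{coeff}, every difference class on $X$ becomes divisible by $N$ on $X_F$. Now apply Proposition \ref{divisible} to $X_F$.
\end{proof}

\section{Counting stably free modules}\label{sec:ex}
In this section $k$ is any finite field and $d=n+1\ge3$. We construct explicit rows over a Laurent polynomial extension, in the spirit of R.~G.~Swan \cite{Sw}. We tell them apart by patching and computing a top Chern class, which is N.~Mohan Kumar's technique \cite{MK}.

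Let $g\in k[x]$ be monic and irreducible of degree $m\ge2$. Put
\[
C=\PP^1\setminus V(g),\qquad Y=C^n,\qquad X=Y\times\Gm=\Spec(A).
\]
Let $x_1,\dots,x_n,t$ be the coordinates. Define regular functions on $Y$ by
\[
a_r=\frac{x_r}{g(x_r)},\qquad \varepsilon=\prod_{r=1}^n\frac{g(0)}{g(x_r)}.
\]
On $C$, the function $x/g$ has a simple zero at $0$ and a zero of order $m-1$ at $\infty$, while $1/g$ vanishes to order $m$ at $\infty$. Hence
\[
V(a_1,\dots,a_n)=\{y\}\sqcup Z,
\]
where $y=(0,\dots,0)$ is a reduced rational point and $Z$ is finite of degree $m^n-1$. The function $\varepsilon$ is $1$ at $y$ and $0$ on the scheme $Z$. It follows that
\[
v_j=(a_1,\dots,a_n,\ 1-\varepsilon+\varepsilon t^j)
\]
is unimodular over $A$ for every $j\ge0$. Let $P_j=A^d/Av_j$. The module $P_0$ is free.

\begin{theorem}\label{example}
Let $\mu=\gcd(m,N)$. If $P_i\cong P_j$, then $i\equiv j \bmod \mu$. If \textup{(\textbf H)} holds, then $G/N\cong\Z/\mu$, and every stably free $A$-module of rank $d-1$ is isomorphic to exactly one of $P_0,\dots,P_{\mu-1}$.
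\end{theorem}

\begin{proof}
Every closed point of $(\PP^1)^d$ outside $Y\times\PP^1$ has degree divisible by $m$. So the degree defines a homomorphism
\[
\deg:\CH_0(Y\times\PP^1)\to\Z/m.
\]
In the same way $\CH_0(Y)=\Z/m$, since $\CH_0((\PP^1)^n)=\Z$ and the boundary of $Y$ contains a point of degree exactly $m$.

Suppose that $P_i\cong P_j$, so that $v_j=\sigma v_i$ for some $\sigma\in\GL_d(A)$. Consider the vector $v_j$ on $Y\times\Spec k[t]$, and the vector
\[
v'=(a_1,\dots,a_n,\ (1-\varepsilon)t^{-i}+\varepsilon)
\]
on $Y\times\Spec k[t^{-1}]$. On the overlap, $v_j=\sigma\operatorname{diag}(1,\dots,1,t^i)\,v'$. So the two vectors patch to a section of a rank $d$ bundle $\mathcal V$ on $Y\times\PP^1$, which is trivial on both charts. The zero scheme of this section is
\[
\big(\{y\}\times V(t^j)\big)\ \sqcup\ \big(Z\times V(t^{-i})\big).
\]
It is finite, so it represents $c_d(\mathcal V)$. Therefore
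\begin{equation}\label{degree}
\deg c_d(\mathcal V)=j+i(m^n-1)=j-i\quad\text{in }\Z/m.
\end{equation}

Let $H$ be the divisor $t=0$. Since $\mathcal V$ is trivial away from $H$, the class $[\mathcal V]-d$ is pushed forward from $K_0(Y)$. This group is generated by restrictions of line bundles $L$ on $(\PP^1)^n$. Thus
\[
[\mathcal V]-d=\sum_L r_L\big([L]-[L(-H)]\big),\qquad r_L\in\Z.
\]
Put $h=[H]$ and $\lambda_L=c_1(L)$. Since $h^2=0$, the total Chern class of $\mathcal V$ is
\[
\prod_L\Big(\frac{1+\lambda_L}{1+\lambda_L-h}\Big)^{r_L}=1+h\sum_L\frac{r_L}{1+\lambda_L}.
\]
Hence $c_d(\mathcal V)=(-1)^n\sum_Lr_L\,h\lambda_L^n$. If $L$ has multidegree $(b_1,\dots,b_n)$, then $h\lambda_L^n$ has degree $n!\,b_1\cdots b_n$. Comparing with \eqref{degree} gives $i\equiv j \bmod\mu$.

Now assume (\textbf H). Since $X=Y\times\Gm$, we have
\[
G\cong H^{2n+1,n+1}(Y,\Z)\oplus\CH_0(Y).
\]
Modulo $N$, the first summand embeds in $H^{2n+1,n+1}(Y,\Z/N)$, which is zero by Lemma \ref{etale}(1). Thus $G/N\cong\Z/\mu$. By Theorem \ref{main}, there are at most $\mu$ stably free modules of rank $d-1$ up to isomorphism. The modules $P_0,\dots,P_{\mu-1}$ are pairwise non-isomorphic, so they exhaust the list.
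\end{proof}

\end{document}
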